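\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{as}{Assumption}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Speed and genealogy of a branching random walk with selection and stretched exponential tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the branching random walk in which only the $N$ rightmost particles of each generation survive, for steps whose tail decays as $e^{-x^r}$ with $r\in(0,1)$. For light tails the genealogy of this system is expected to be the Bolthausen--Sznitman coalescent on the time scale $(\log N)^3$, and for polynomial tails it is known to be a star. We show that a third behaviour occurs in between. For $r>2/3$ the ancestral lines converge, on the time scale $\log_2N$, to coalescing directed polymers in an $r$-stable environment. For every $r\in(0,1)$ we determine the speed up to an error $O((\log N)^{1/r-2})$. It contains a $\log\log N$ correction when $r>2/3$.

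\medskip
\noindent\textbf{Keywords:} branching random walk, selection, stretched exponential random variables, genealogy, directed polymer

\smallskip
\noindent\textbf{AMS 2020 subject classification:} 60J80, 60K35, 60K37, 60F10.
\end{abstract}

\section{Introduction}

We study the $N$-particle branching random walk, a model of a population under selection that goes back to Brunet and Derrida \cite{BD97}. There are $N$ particles on the real line. In each generation every particle is replaced by two children, which make independent steps from the position of their parent, and the $N$ rightmost children are kept. One asks for the speed, the shape and the genealogy of the cloud of particles when $N$ is large.

Two regimes have been studied in detail. For light-tailed steps the speed approaches a finite limit at rate $(\log N)^{-2}$, see \cite{BG10}. The genealogy was predicted in \cite{BDMM07} to be the Bolthausen--Sznitman coalescent on the time scale $(\log N)^3$, and this was proved for a related model in \cite{BBS13}. For polynomial tails the speed was found in \cite{BM14}, and the genealogy was shown to be star-shaped in \cite{PRT22}.

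Between them lie the stretched exponential tails $e^{-x^r}$, $r\in(0,1)$. Without selection, the law of large numbers for the maximum is due to Gantert \cite{G00}, its large deviations to Dyszewski, Gantert and H\"ofelsauer \cite{DGH20}, and its fluctuations are described in \cite{DGH23,DG22}. With selection, Penington, Roberts and Talyig\'as \cite[Section 1.6]{PRT22} posed the speed, the spatial distribution and the genealogy as open problems. As far as we know, the only result since then is the leading order $(\log2)(\log N)^{1/r-1}$ of the speed \cite{T22}.

Our main result, Theorem~\ref{thm:gen}, determines the genealogy and the spatial distribution for $r>2/3$. The limiting tree is formed by directed polymers in dimension $1+1$, whose space variable is the \emph{time} of the particle system. Theorem~\ref{thm:speed} gives an expansion of the speed for all $r$. For $r\le2/3$ we show that coalescence occurs on the time scale $\log_2N$ with probability bounded below, but we do not identify a limit. Analogies between polymers and genealogies under selection were explored numerically in \cite{BDS08}, and Poisson--Dirichlet genealogies appear in the solvable models of \cite{C16,SW23}. Unlike those, our limit is not a time-homogeneous Markov coalescent.

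Section~\ref{sec:prel} introduces the particle system and the polymer. Section~\ref{sec:main} contains the results and the picture behind them, and Section~\ref{sec:proofs} contains the proofs.

\section{Preliminaries}\label{sec:prel}

Limits are taken as $N\to\infty$ unless stated otherwise. We write $C$ for positive constants which may change from line to line, $O_\P(1)$ for tight sequences, and $o_\P(1)$ for sequences tending to $0$ in probability. The standard normal density is $\varphi$.

\subsection{Step size distribution}

\begin{as}\label{as}
The step $X$ is non-negative, and there are $r\in(0,1)$ and a slowly varying function $a$ such that
\[
\bar F(x):=\P(X>x)=a(x)e^{-x^r},\qquad x\ge0.
\]
\end{as}

A constant factor in the exponent can be removed by scaling. Non-negative steps are also assumed in \cite{BM14,PRT22}. Let $\kappa_j$ be the cumulants of $X$ and $\sigma^2=\kappa_2$. The scales of the problem are
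\begin{equation}\label{scales}
\ell=\lceil\log_2N\rceil,\qquad w=\bigl\lceil\sigma\ell^{3/2}(\log N)^{-1/r}\bigr\rceil,\qquad L=\inf\Bigl\{x:\bar F(x)\le\frac1{Nw}\Bigr\}.
\end{equation}
Then $Nw\bar F(L)\to1$, $L^r=\log N+O(\log\ell)$ and $w=o(\sqrt\ell)$. Moreover $w\to\infty$ if $r>2/3$, and $w$ is bounded otherwise.

\subsection{Branching random walk with selection}\label{sec:model}

Let $x_t(1)\ge\dots\ge x_t(N)$ be the positions at time $t$. We call $i$ the rank of the particle at $x_t(i)$ and put $Y_t=x_t(N)$. Given iid copies $X_{t,i,e}$ of $X$, the positions at time $t+1$ are the $N$ largest of the numbers $x_t(i)+X_{t,i,e}$, where $i\le N$ and $e\in\{1,2\}$. Ties are broken by the lexicographic order of $(i,e)$. We use three elementary facts, see \cite[Section 3]{BG10} and \cite[Section 2.3]{PRT22}.
\begin{itemize}
\item \emph{Doubling.} If $k$ particles are in $[x,\infty)$ at time $t$, then at least $\min\{N,2^nk\}$ are there at time $t+n$. Hence $Y$ is non-decreasing and $x_t(1)\le Y_{t+\ell}$.
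\item \emph{Monotonicity.} A system that starts further left, makes smaller steps, or keeps any set of at most $N$ children, is dominated rank by rank.
\item \emph{Speed.} The limit $v_N=\lim_{t\to\infty}Y_t/t$ exists a.s.\ and is deterministic. If all particles start at $0$, then $v_N\le\E[x_n(1)]/n$ for every $n$, by subadditivity.
\end{itemize}

The system regenerates. Take $z$ with $0<\bar F(z)<1$, and suppose that for $0\le j<\ell$ the step $X_{t+j,i,e}$ exceeds $z$ exactly when $i\le2^j$. This has positive probability, and then all particles at time $t+\ell$ descend from the particle of rank $1$ at time $t$. So, seen from its leftmost particle, the system has a unique stationary version indexed by $t\in\Z$, and every other version eventually agrees with it. We work with this version unless stated otherwise. By the ergodic theorem, $\E[Y_1-Y_0]=v_N$.

Sample $n$ particles at time $0$, independently and uniformly. Let $T_{ij}$ be the number of generations back to the most recent common ancestor of the $i$th and the $j$th of them.

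\subsection{Directed polymer}

Let $\Pi=(\Pi_k)_{k\in\Z}$ be independent Poisson processes on $\R^2$ with intensity $e^{-ry}\,ds\,dy$. Thus $\sum_{(s,y)\in\Pi_k}e^y\delta_s$ is an $r$-stable random measure. A \emph{stationary solution} is a sequence $(f_k)_{k\in\Z}$ of random $C^1$ functions with $f_k(0)=0$ and the following properties.
\begin{enumerate}[(P1)]
\item There are random constants $\mathcal Z_k\in(0,\infty)$ such that
\begin{equation}\label{polymer}
e^{f_{k+1}(t)}=\frac1{\mathcal Z_k}\sum_{(s,y)\in\Pi_k}e^{f_k(s)+y-(t-s)^2/2},\qquad t\in\R.
\end{equation}
\item The law of $(f_k',\Pi_k)_{k\in\Z}$ is invariant under shifts of $k$ and under translations of $s$, and $\E|f_0'(0)|<\infty$.
\item For each $k$, the sequence $(\Pi_j)_{j\ge k}$ is independent of $(f_j,\Pi_{j-1})_{j\le k}$.
\end{enumerate}
The solution is \emph{flat} if $f_0(t)/t\to0$ a.s.\ as $|t|\to\infty$.

Let $\pi_k(t,\cdot)$ be the probability measure that gives $s$ a mass proportional to the corresponding term in \eqref{polymer}. A \emph{lineage} is the Markov chain that moves from the point $t$ on level $k+1$ to the point $s$ on level $k$ with probability $\pi_k(t,s)$. Start $n$ lineages at the point $0$ on level $0$. Given $(f,\Pi)$, let them move independently, except that lineages which meet on a negative level stay together. Let $-\tau_{ij}$ be the level on which lineages $i$ and $j$ merge.

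\section{Main results}\label{sec:main}

Recall \eqref{scales}. We begin with the speed.

\begin{theorem}[Speed]\label{thm:speed}
Let Assumption~\ref{as} hold. Then
\[
v_N=\frac{L}{\log_2(Nw)}+\sum_{j=1}^{\lceil r/(1-r)\rceil}\frac{\kappa_j}{j!}\Bigl(\frac{\log(Nw)}L\Bigr)^{j-1}+O\bigl((\log N)^{1/r-2}\bigr).
\]
\end{theorem}

\begin{remark}
If $a(x)$ converges to a positive constant, the first term equals
\[
(\log2)\Bigl(\log N+\Bigl(\frac32-\frac1r\Bigr)_+\log\log N\Bigr)^{1/r-1}
\]
up to the stated error. The threshold $r=2/3$ also appears for the maximum without selection \cite{DGH23}.
\end{remark}

The next theorem is our main result.

\begin{theorem}[Genealogy and shape, $r>2/3$]\label{thm:gen}
Let Assumption~\ref{as} hold with $r>2/3$. Then for every $n$,
\[
\Bigl(\frac{T_{ij}}{\log_2N}\Bigr)_{1\le i<j\le n}\ \xrightarrow{\ d\ }\ (\tau_{ij})_{1\le i<j\le n},
\]
where the $\tau_{ij}$ are defined from the flat stationary solution. Moreover, the empirical distribution of the points $(\log N)^{1-1/r}(x_0(i)-Y_0)$, $i\le N$, converges in probability to the exponential law with mean $1$.
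\end{theorem}

The limit depends on $X$ only through $r$. It has the following properties.

\begin{theorem}[Directed polymer]\label{thm:pol}
Let $r\in(2/3,1)$.
\begin{enumerate}[(a)]
\item There is exactly one flat stationary solution, and it is a function of $\Pi$.
\item Almost surely $\tau_{ij}<\infty$.
\item The ranked masses of $\pi_{-1}(0,\cdot)$ have the Poisson--Dirichlet law $\mathrm{PD}(r,0)$, so that $\P(\tau_{12}=1)=1-r$. Furthermore, $\P(\tau_{12}>j)\ge1/(Cj^2)$ for all $j\ge1$.
\end{enumerate}
\end{theorem}

By (c), the limiting tree is not a star. Nor is it a time-homogeneous Markov coalescent, for which $\tau_{12}$ would have an exponential tail.

For the remaining values of $r$ our result is weaker. A particle has at most $2^k$ descendants after $k$ generations, so $\P(T_{12}\le\log_2N-j)\le2^{-j}$. Coalescence sets in as early as this bound allows.

\begin{theorem}[Genealogy, $r\le2/3$]\label{thm:small}
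Let Assumption~\ref{as} hold with $r\le2/3$. There is a constant $C$ such that for every $n$,
\[
\liminf_{N\to\infty}\P\Bigl(\max_{i<j\le n}T_{ij}\le\log_2N+C\Bigr)>0.
\]
\end{theorem}

Here is the picture behind these results. A step of size about $L$ founds a family, called a tribe as in \cite{BM14}. The tribe needs about $\ell$ generations to reach size $N$, so $v_N\approx L/\ell$. Meanwhile it spreads over a distance $\sigma\sqrt\ell$, which the cloud crosses in about $w$ generations. Hence the founders from about $w$ generations compete with each other, and $N$ is replaced by $Nw$.

Now let $r>2/3$ and $\theta\approx L^{r-1}$. The share of a tribe in the population is proportional to a product of three factors. The first depends on the position of the cloud when the tribe was founded. The second is $e^y$, where $y$ is essentially $\theta(X-L)$ for the founding step $X$ and has intensity $e^{-ry}$. The third is a Gaussian function of the age of the tribe, with width $w$. If the time axis is cut into pieces of length about $\ell$ and the pieces are stacked, this becomes \eqref{polymer}.

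The main difficulty is to show that the stationary front is regular on the time scale $w$. We deduce this from Theorem~\ref{thm:speed}, whose error term is of exactly the required order. The remaining ambiguity is a possible random slope of $f_0$, and it does not affect the genealogy.

\section{Proofs}\label{sec:proofs}

\subsection{Auxiliary results}

Fix $\delta\in(0.9,1)$ with $r\delta^{r-1}<1$. Then fix $\gamma$ and $\eps\in(0,1/4)$ with
\[
r\delta^{r-1}<\gamma<1-\eps,\qquad(1+4\eps)\delta^{1-r}<1.
\]
Put $\psi(x)=e^{x+\eps|x|}$. This function is increasing, and $\psi(x+y)\le\psi(x)\psi(y)$. A step is \emph{big} if it exceeds $\delta L$. For large $N$ we have $\bar F(\delta L)\le N^{-0.9}$. Let $\xi$ have the law of $X$ given $X\le\delta L$, and let $\Lambda(\zeta)=\log\E[e^{\zeta\xi}]$. For a real parameter $c$ define
\begin{equation}\label{theta}
\theta=\frac{\log(Nw)+c}L,\qquad v=v(c)=\frac{\log2+\Lambda(\theta)}\theta,\qquad\bar v=v-\Lambda'(\theta),\qquad n_*=\frac L{\bar v}.
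\end{equation}
The parameter $c$ may depend on $N$ but stays in a bounded set. All statements hold for $N\ge N_0$, where $N_0$ may depend on that set. The constants $C$ do not depend on it. Note that $\theta\sim L^{r-1}\to0$.

\begin{lemma}\label{lem:tail}
Let $p(x)=\P(X>\delta L,\ \theta(X-L)>x)$.
\begin{enumerate}[(a)]
\item For $|x|\le\sqrt\ell$ we have $1/C\le Nw\,e^{rx}p(x)\le C$, and $Nw\,e^{rx}p(x)\to1$ locally uniformly.
\item For $x\in\R$ and $y\ge0$ we have $p(x-y)\le Ce^{\gamma y}p(x)$. Moreover,
\begin{equation}\label{minpsi}
\E\bigl[\min\{1,\psi(\theta(X-L)-x)\};\,X>\delta L\bigr]\le Cp(x).
\end{equation}
\item Fix $R$ and $j\ge1$. Uniformly for $0\le\re\zeta\le(1+3\eps)\theta$ and $|\im\zeta|\le R\theta$, we have $\Lambda(\zeta)\to0$ and $\Lambda^{(j)}(\zeta)\to\kappa_j$. Also $\Lambda^{(j)}(0)=\kappa_j+O(N^{-1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the slow variation of $a$ and from
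\[
(L+x/\theta)^r-L^r=rx\bigl(1+O(\ell^{-1}\log\ell)\bigr)+O(x^2/\ell).
\]
For $\delta L\le z_1\le z_2$ we have $z_2^r-z_1^r\le r(\delta L)^{r-1}(z_2-z_1)$, and Potter's bounds give $a(z_1)/a(z_2)\le2z_2/z_1\le2e^{(z_2-z_1)/(\delta L)}$. This proves the first claim in (b). The left side of \eqref{minpsi} is at most $p(x)+\sum_{j\ge0}e^{-(1-\eps)j}p(x-j-1)\le Cp(x)$.

For $0\le x\le\delta L$ we have $(1+3\eps)\theta x\le(1+4\eps)\delta^{1-r}x^r$, and $\E[X^je^{qX^r}]<\infty$ for $q<1$. So (c) follows from dominated convergence and $\E[X^j;X>\delta L]=O(N^{-1/2})$.
\end{proof}

It follows that
\begin{equation}\label{asymp}
\theta v\to\log2,\qquad\theta\bar v\to\log2,\qquad n_*\sim\ell,\qquad-v'(c)\sim(\log2)(\log N)^{1/r-2}.
\end{equation}
Also $w$ is of the order $\max\{1,\theta\sqrt\ell\}$, and $w\log2\sim\theta\sigma\sqrt\ell$ if $r>2/3$.

\subsubsection*{A single tribe}

By a \emph{tree} we mean a binary branching random walk without selection, with steps distributed as $\xi$ and started at $0$. For a vertex $u$ of generation $|u|=n$ at position $V(u)$, define its \emph{gain} $U(u)=\theta(V(u)+L-v(n+1))$ and its \emph{weight}
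\begin{equation}\label{weight}
2^{-n}e^{\theta V(u)-n\Lambda(\theta)}=e^{\theta(V(u)-vn)}\ \ge\ \frac{e^{U(u)-c}}{Nw}.
\end{equation}
Let $Z_n(x)$ be the number of vertices of generation $n$ with gain at least $x$. Put $K=(\log\ell)^{2/r}$, and let $Z_n^\circ(x)$ count only those among them whose ancestral line has no step larger than $K$. Let $n_1=\lceil n_*\rceil$ if $r>2/3$ and $n_1=\ell+2$ otherwise. The proof of the next lemma uses Biggins' method of complex martingales \cite{B92}.

\begin{lemma}\label{lem:tree}
There is a function $\W\ge1$ of the tree, with $\E[\W]\le2$, such that the following hold.
\begin{enumerate}[(a)]
\item Every vertex satisfies $\theta(V(u)-v|u|)\le\log\W-\eps|u|/3$. For each fixed $\Gamma>0$ with $2\Gamma\le\eps w$,
\[
Z_n(x)\le C_\Gamma\,e^cN\,\W\,\psi(-x)\,e^{-\Gamma|n-n_*|/w}\qquad\text{for all }n\ge\ell/2,\ x\in\R.
\]
\item If $r>2/3$, then for each $R$, uniformly for $|x|\le R$ and $|n-n_*|\le Rw$,
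\[
\frac{Z_n(x)}N=\frac{e^{c-x}}{2\log2}\,\varphi\Bigl(\frac{n-n_*}w\Bigr)+o_\P(1),
\]
and the same is true for $Z_n^\circ$.
\item There is a constant $C_0$ such that, with probability at least $3/4$, we have $Z_n^\circ(c-C_0)\ge2N$ for all $n\in[n_1,n_1+4w]$. In this case the tree is called \emph{good}.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the martingales $W_n(\zeta)=2^{-n}e^{-n\Lambda(\zeta)}\sum_{|u|=n}e^{\zeta V(u)}$ on the rectangle $D_R=\{|\re\zeta-\theta|\le\eps\theta,\ |\im\zeta|\le R\theta\}$. Let $q=(1+3\eps)/(1+2\eps)$. For $\zeta$ within distance $\eps\theta$ of $D_R$, the von Bahr--Esseen inequality and the proof of Lemma~\ref{lem:tail}(c) give
\[
\E|W_{n+1}(\zeta)-W_n(\zeta)|^q\le C2^{n(1-q)}e^{n(\Lambda(q\re\zeta)-q\re\Lambda(\zeta))}\,\E|W_1(\zeta)-1|^q\le2^{n(1-q)/2}\,o(1).
\]
Apply Cauchy's formula on the contour at distance $\eps\theta$ from $D_R$ and sum over $n$. This yields
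\begin{equation}\label{unif}
\E\Bigl[\sup_n\sup_{\zeta\in D_R}|W_n(\zeta)-1|\Bigr]\to0.
\end{equation}
We put $\W=\sup_n\sup_{D_1}|W_n|$.

(a) The first claim follows from $W_n((1+\eps)\theta)\le\W$ and \eqref{asymp}. For $|\lambda-\theta|\le\eps\theta$ let $\mu_{n,\lambda}=2^{-n}e^{-n\Lambda(\lambda)}\sum_{|u|=n}e^{\lambda V(u)}\delta_{V(u)}$. For $|\omega|\le R\theta$ its Fourier transform is
\begin{equation}\label{fourier}
\hat\mu_{n,\lambda}(\omega)=W_n(\lambda+i\omega)\exp\bigl(in\omega\Lambda'(\lambda)-n\omega^2(\sigma^2+o(1))/2\bigr).
\end{equation}
By Esseen's concentration inequality \cite[Chapter 1]{P95}, every interval of length $1/\theta$ has mass at most $C\theta^{-1}\int_{-\theta}^\theta|\hat\mu_{n,\lambda}|$. For $n\ge\ell/2$ this is at most $C\W/w$. With $z=v(n+1)-L+x/\theta$ we therefore get
\[
Z_n(x)\le C\W w^{-1}\exp\bigl(n(\log2+\Lambda(\lambda))-\lambda z\bigr).
\]
By \eqref{theta} and Taylor's formula, the exponent is at most
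\[
\theta L-\lambda x/\theta-(\lambda-\theta)\bar v(n-n_*)+n\sigma^2(\lambda-\theta)^2.
\]
Take $\lambda=\theta(1\pm2\Gamma/w)$, with the sign of $n-n_*$. Since $2\theta\bar v\to2\log2>1$, $n_*\theta^2\le Cw^2$ and $\theta\to0$, the last two terms add up to at most $C_\Gamma-\Gamma|n-n_*|/w$. Finally $e^{\theta L}=Nwe^c$ and $e^{-\lambda x/\theta}\le\psi(-x)$.

(b) With $\phi_0(y)=e^{-y}\1_{y\ge0}$ we have
\[
Z_n(x)=Nw\,e^{c-x-\theta v}\int\phi_0(\theta(y-z))\,\mu_{n,\theta}(dy).
\]
Let $\phi$ be continuous and integrable, with compactly supported Fourier transform. As $\theta\sqrt n\to\infty$, Fourier inversion with \eqref{unif} and \eqref{fourier} gives, uniformly in $z$ and $n\ge\ell/2$,
\[
\theta\sigma\sqrt n\int\phi(\theta(y-z))\,\mu_{n,\theta}(dy)=\varphi\Bigl(\frac{z-n\Lambda'(\theta)}{\sigma\sqrt n}\Bigr)\int\phi+o_\P(1).
\]
This extends to $\phi_0$, which lies between two such functions whose integrals are arbitrarily close to $1$, see \cite{GV81}. In the stated range, $\theta\sigma\sqrt n\sim w\log2$ and the argument of $\varphi$ is $(n-n_*)/w+o(1)$. This proves the claim for $Z_n$.

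The vertices of generation $n\le2\ell$ with an ancestral step above $K$ have expected total weight at most $n\E[e^{\theta\xi};\xi>K]\le C\ell e^{-(\log\ell)^2/C}$. By \eqref{weight}, they change $Z_n(x)$ by $o_\P(N)$, uniformly in the stated range.

(c) For $r>2/3$ this follows from (b). Let $r\le2/3$. Then $w$ and $\ell\theta^2$ are bounded, and $2^n\ge4N$. By the inequalities of Chebyshev and Markov, the following holds with probability at least $3/4$ if $C$ is large. For each $n\in[n_1,n_1+4w]$, at least half of the vertices of generation $n$ satisfy $V(u)\ge n\E[\xi]-C\sqrt\ell$ and have no ancestral step above $K$. Since $n(\Lambda(\theta)-\theta\E[\xi])=O(1)$, their gain is at least $c-C_0$.
\end{proof}

\subsubsection*{Decomposition into tribes}

From time $0$ on we construct the system as follows. A \emph{slot} $(s,i,e)$, $s\ge0$, stands for the $e$th child of the particle of rank $i$ at time $s$. Attach to every slot a copy of $X$ and a tree, and attach a tree to each particle at time $0$, all independently. Every particle will be a vertex of one of the trees. The particles at time $0$ are the roots of the $N$ \emph{initial trees}.

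If the variable of a slot is big, the child makes this step and becomes the root of the tree of the slot. We then call this tree a \emph{tribe}, with \emph{date} $s$, and the child its \emph{founder}. Otherwise the child is the $e$th child of its parent in the parent's tree, and makes the step prescribed there. Given the history of the particles, the steps are iid copies of $X$, as required.

Every vertex of a tribe has a time and a position, whether or not it is alive in the system. The \emph{height} of the position $x$ at time $t$ is $\theta(x-vt)$, and we put
\[
g(t)=\theta(Y_t-vt).
\]
For a tribe $\alpha$ with date $s_\alpha$ and founding step $X$, let $\eta_\alpha$ be the height of the founder's parent plus $\theta(X-L)$. A vertex $u$ of $\alpha$ then has time $s_\alpha+|u|+1$ and height $\eta_\alpha+U(u)$. The tribe is \emph{old} at time $t>s_\alpha$ if $t-s_\alpha-1\ge\ell/2$, and \emph{young} otherwise. A vertex is \emph{cut} if it, or one of its ancestors, has a living parent in the tribe but is not born because its slot carries a big step.

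Let $n_0=\lceil K^{1/(1-r)}\rceil$ and $K'=Kn_0$. Then $\theta K'\to0$.

\begin{lemma}\label{lem:event}
There is an event $\cE$ with $\P(\cE^c)\le N^{-1/20}$ on which, up to time $\ell^3$, the following hold.
\begin{enumerate}[(E1)]
\item At each time, the young tribes have at most $N^{3/4}/2$ vertices in total.
\item No child of a particle of rank below $N^{3/4}$ makes a big step.
\item The vertices of the initial trees at time $t$ have height at most $\theta x_0(1)+2\log N-\eps t/3$.
\item In each tribe and each generation $n\le2\ell$, the cut vertices have total weight at most $1/\ell$.
\item A vertex of a tribe at time $t$ is alive if it is not cut, has no ancestral step above $K$ within the tribe, and has height larger than $g(t)+\theta K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A given generation has more than $N^{0.2}$ big steps with probability at most $2N^{-0.1}$. This gives (E1), and a union bound gives (E2). With probability at least $1-2/N$ all initial trees have $\W\le N^2$, which gives (E3).

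Given the variables and trees of all slots up to the date of a tribe, a fixed vertex of generation $n$ is cut with probability at most $nN^{-0.9}$. So the sum of all the weights in (E4) has expectation at most $C\ell^5N^{-0.8}$, and Markov's inequality gives (E4).

For (E5), note that $\bar F(K')=e^{-o(n_0)}$ and $2^{n_0}=N^{o(1)}$. By Chebyshev's inequality, a given generation has at least $N2^{1-n_0}$ steps above $K'$ with probability at least $1-N^{-1/2}$. If this happens in every generation up to time $\ell^3$, doubling gives $Y_{t+n_0}\ge Y_t+Kn_0$, and hence
\[
Y_t\ge Y_{t'}+K(t-t')-K',\qquad0\le t'\le t\le\ell^3.
\]
Now take a vertex at time $t$ which is neither cut nor alive and has no ancestral step above $K$. The first vertex on its ancestral line which is not alive was removed by selection, at some time $t'\le t$. So the position of our vertex is at most $Y_{t'}+K(t-t')\le Y_t+K'$.
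\end{proof}

Divide time into blocks $I_b=[bw,(b+1)w)\cap\Z$ and put
\begin{gather*}
G_b=\min_{t\in I_b}g(t),\qquad H_b=\max\{\eta_\alpha:s_\alpha\in I_b,\ \alpha\text{ good}\},\\
\Sigma_b=\inf\Bigl\{h:\sum_{s_\alpha\in I_b}\W_\alpha\psi(\eta_\alpha-h)\le1\Bigr\}.
\end{gather*}
Lemma~\ref{lem:tree}(a) gives an upper bound. For $t\in I_b$ and $h\in\R$, the number of vertices of old tribes at time $t$ with height at least $h$ is at most
\begin{equation}\label{upper}
C_\Gamma\,e^cN\sum_{0\le b'<b}e^{-\Gamma|b-b'-n_*/w|}\,\psi(\Sigma_{b'}-h).
\end{equation}
For a lower bound let $B=\lceil n_1/w\rceil+1$. On $\cE$, for $b\ge0$ with $(b+B+2)w\le\ell^3$,
\begin{equation}\label{lower}
\min\{G_{b+B},G_{b+B+1}\}\ge H_b+c-C_0-1.
\end{equation}
Indeed, at any time in $I_{b+B}\cup I_{b+B+1}$, a good tribe dated in $I_b$ is in a generation $n\in[n_1,n_1+4w]$. By (E4) and \eqref{weight}, fewer than $N$ of the vertices counted by $Z_n^\circ(c-C_0)\ge2N$ are cut. If \eqref{lower} failed, more than $N$ of them would be alive by (E5).

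The next lemma links the two bounds.

\begin{lemma}\label{lem:stop}
Let $h$ be a random level determined by the system up to time $bw$. Let $\Phi\ge0$ be a function of a tree, and let $x\ge0$. Then
\begin{gather}
\P(\Sigma_b>h)\le C\,\P(H_b>h),\label{stop1}\\
\E\Bigl[\sum_{s_\alpha\in I_b}\Phi_\alpha\1_{\eta_\alpha>h-x};\ H_b\le h\Bigr]\le Ce^{\gamma x}\,\E[\Phi].\label{stop2}
\end{gather}
\end{lemma}

\begin{proof}
Reveal the slots of the block one by one, in the order of their dates. The height of the parent is known before a slot is revealed. Let $p_j$ be the conditional probability that the $j$th slot founds a tribe with $\eta>h$. Let $\nu$ be the first slot that founds a good tribe with $\eta>h$, or the last slot if there is none. The tree of a slot is independent of its step and of the past, so $\E[\sum_{j\le\nu}p_j]\le\frac43\P(H_b>h)$.

By Lemma~\ref{lem:tail}(b), the conditional means of $\Phi\1_{\eta>h-x}$ and $\W\min\{1,\psi(\eta-h)\}$ for the $j$th slot are at most $Ce^{\gamma x}\E[\Phi]p_j$ and $Cp_j$. (Both variables are $0$ if no tribe is founded.) On $\{H_b\le h\}$ the slots $j\le\nu$ are all the slots, which proves \eqref{stop2}. Since $\W\ge1$, the event $\Sigma_b>h$ implies $\sum_\alpha\W_\alpha\min\{1,\psi(\eta_\alpha-h)\}\ge1$. Markov's inequality on $\{H_b\le h\}$ gives \eqref{stop1}.
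\end{proof}

\subsection{Main steps}

We treat the particle system first. In doing so we use two facts about the polymer: the uniqueness in Theorem~\ref{thm:pol}(a), and Theorem~\ref{thm:pol}(b). They are proved afterwards, without reference to the particle system.

\subsection*{Branching random walk with selection}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
We show that $v(A)\le v_N\le v(-A)$ for some constant $A$. The theorem then follows from \eqref{asymp} and a Taylor expansion of $\Lambda$ in $v(0)$, using Lemma~\ref{lem:tail}(c).

\medskip\noindent\textbf{Lower bound.} A tribe dated in $I_0$ with $\theta(X-L)>-x$ has $\eta>G_0-x$. There are $2Nw$ slots in the block, so Lemma~\ref{lem:tail}(a) gives
\[
\P(H_0\le G_0-x)\le\exp(-e^{rx}/C),\qquad0\le x\le\sqrt\ell.
\]
Since $Y$ is non-decreasing, we always have $G_0+c-G_{B+i}\le C\ell$ for $i=0,1$. Together with \eqref{lower} and Lemma~\ref{lem:event}, this yields
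\begin{equation}\label{positive}
\E\bigl[(G_0+c-G_{B+i})_+\bigr]\le C,\qquad i=0,1.
\end{equation}
By stationarity, $\theta(v_N-v)Bw=\E[G_B-G_0]\ge c-C$. So $v_N\ge v(A)$ for large $A$.

\medskip\noindent\textbf{Upper bound.} Start all particles at $0$. Take $c=-A$ and $\Gamma=\eps/2$, and put
\[
R_b=\max_{0\le b'<b}\Bigl(\Sigma_{b'}-\frac\Gamma3|b-b'-n_*/w|\Bigr).
\]
Then \eqref{upper} is at most $Ce^{-A}N\psi(R_b-h)$. Work on $\cE$ and consider a particle of rank $i\ge N^{3/4}$ and height $h$ at a time $t\in I_b$, $t\le\ell^3$. If $h>2\log N$, then (E1) and (E3) give $i/2\le Ce^{-A}N\psi(R_b-h)$. So in any case, for large $A$,
\begin{equation}\label{rank}
h\le\max\{R_b-A/2,\,2\log N\}+\frac{\log(N/i)}{1-\eps}.
\end{equation}
Define $\chi_b$ like $\Sigma_b$, but with $\eta_\alpha$ replaced by $\theta(X-L)+(1-\eps)^{-1}\log(N/i)$, where $i$ is the rank in the founding slot. By (E2) and \eqref{rank},
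\begin{equation}\label{recursion}
\Sigma_b\le\max\{R_b-A/2,\,2\log N\}+\chi_b.
\end{equation}
The variable $\chi_b$ depends only on the slots of $I_b$, so the $\chi_b$ are iid. By Markov's inequality as in Lemma~\ref{lem:stop}, and by Lemma~\ref{lem:tail},
\[
\P(\chi_b>x)\le Cw\sum_{i=1}^N(N/i)^{\gamma/(1-\eps)}p(x)\le Ce^{-rx},\qquad0\le x\le\sqrt\ell.
\]

Define $\Sigma_b^*$ recursively by equality in \eqref{recursion}, with $R_b$ computed from $\Sigma^*$ and with $\chi_b$ replaced by $\min\{(\chi_b)_+,\sqrt\ell\}$. By independence, the numbers $m_b=\E[e^{r\Sigma_b^*/2}]$ satisfy
\[
m_b\le CN^r+Ce^{-rA/4}\max_{b'<b}m_{b'}.
\]
For large $A$ this gives $m_b\le CN^r$, and so $\P(\Sigma_b^*>4\log N)\le CN^{-r}$. Hence, outside an event of probability $O(\ell^3e^{-r\sqrt\ell})$, we have $\Sigma_b\le\Sigma_b^*\le4\log N$ for all blocks before time $\ell^3$, and \eqref{rank} gives $g(\ell^3)\le4\log N$. For $n=\ell^3-\ell$ we then have $x_n(1)\le Y_{\ell^3}\le vn+CL$.

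Bounding $x_n(1)$ by the sum of the largest steps of each generation gives $\E[x_n(1)^2]\le Cn^2L^2$. So the exceptional event is negligible by the Cauchy--Schwarz inequality, and
\[
v_N\le\E[x_n(1)]/n\le v(-A)+CL/\ell^3\le v(-A-1).\qedhere
\]
\end{proof}

From now on we choose $c=c_N\in[-A,A]$ such that $v(c)=v_N$. Then $G_{B+i}-G_0$ has mean zero, and \eqref{positive} together with stationarity gives
\begin{equation}\label{regular}
\E|G_{b+B}-G_b|\le C,\qquad\E|G_{b+1}-G_b|\le C\qquad\text{for all }b\in\Z.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Let $m=\lfloor n_*\rfloor$, so that $m\sim\log_2N$, and let $t_k=w\ell^2+km$ for $k\in\Z$. By stationarity we may take the sample at time $t_0$. Let $b_k$ be the index of the block containing $t_k$, and put $h_k=G_{b_k}$. In Steps 1 and 2 we fix $k$ and $S>0$, and all statements are uniform over the times $t$ with $|t-t_{k+1}|\le Sw$.

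\medskip\noindent\textbf{Step 1: a few tribes carry the population.}
By \eqref{regular} and the maximal ergodic inequality,
\begin{equation}\label{lipschitz}
\sup_b\frac{|G_b-h_k|}{1+|b-b_k|}=O_\P(1).
\end{equation}
Since $|B-n_*/w|\le3$, \eqref{regular} also gives $g(t)\ge h_k-O_\P(1)$. By doubling and \eqref{lipschitz}, we have $\theta x_0(1)\le G_{\lceil\ell/w\rceil}+C\ell\le h_k+\ell^2O_\P(1)$. As $t\sim w\ell^2$ and $w\to\infty$, (E3) shows that with high probability the initial trees have no living vertex at time $t$.

For $0\le b\le2\ell^2$, \eqref{stop1} and \eqref{lower} give
\begin{equation}\label{Htail}
\P(\Sigma_b>G_{b-1}+x)\le C\P(H_b>G_{b-1}+x)\le C\P(G_{B+1}-G_0>x-C)+C\P(\cE^c).
\end{equation}
Take $x=M(1+|b-b_k|)$ with $M$ large and sum over $b$. By \eqref{regular} the sum is at most $C/M+o(1)$. Combining this with \eqref{lipschitz} and enlarging $M$, we obtain
\begin{equation}\label{cone}
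\Sigma_b\le h_k+M(1+|b-b_k|)\qquad\text{for all }0\le b\le2\ell^2,
\end{equation}
with probability as close to $1$ as we wish.

Call a tribe \emph{$R$-leading} if $|s_\alpha-t_k|\le Rw$ and $\eta_\alpha>h_k-R$. Call a quantity \emph{small} if it tends to $0$ in probability when first $N\to\infty$ and then $R\to\infty$. We claim that with high probability, leaving aside the at most $N^{3/4}$ particles of young tribes, the following hold at time $t$ for all $h$:
\begin{align}
\#\{\text{particles of height}\ge h\}&\le D\,N\psi(h_k-h),\label{all}\\
\#\{\text{particles of height}\ge h\text{ not in $R$-leading tribes}\}&\le D'\,N\psi(h_k-h),\label{rest}
\end{align}
where $D=O_\P(1)$ and $D'$ is small.

To see this, apply \eqref{upper} on the event \eqref{cone} with $\Gamma=2M$, which is allowed because $w\to\infty$. Block $b$ then contributes at most $C_{M,S}e^{-M|b-b_k|/2}N\psi(h_k-h)$. This proves \eqref{all} and reduces \eqref{rest} to a bounded number of blocks near $b_k$. For each of them, use \eqref{stop2} with $\Phi=\W$ at the level $G_{b-1}+x$. Here $x$ is a constant, so large that $H_b$ is unlikely to exceed this level, see \eqref{Htail}. Since $\gamma<1-\eps$ and $G_{b-1}-h_k=O_\P(1)$, the sum
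\[
\sum_{s_\alpha\in I_b}\W_\alpha\psi(\eta_\alpha-h_k)\1_{\eta_\alpha\le h_k-R}
\]
is small. Lemma~\ref{lem:tree}(a) now gives \eqref{rest}.

Taking $h=g(t)$ in \eqref{all} bounds $g(t)$ from above. Thus $g(t)-h_k=O_\P(1)$.

\medskip\noindent\textbf{Step 2: the sizes of the leading tribes.}
Fix $R$ and apply \eqref{stop2} as above. With $\Phi=1$ it shows that the number of $R$-leading tribes is $O_\P(1)$. Taking for $\Phi$ the minimum of $1$ and the maximal error in Lemma~\ref{lem:tree}(b), we see that all of them satisfy the conclusion of that lemma. They also satisfy $\eta_\alpha-h_k=O_\P(1)$, because $\eta_\alpha\le\Sigma_b$ when $s_\alpha\in I_b$.

Let $x\ge0$ and $n=t-s_\alpha-1$. The number of living members of a leading tribe $\alpha$ at time $t$ with height at least $g(t)+x$ is at most $Z_n(g(t)+x-\eta_\alpha)$. By (E4), (E5) and \eqref{weight}, it is at least $Z_n^\circ(g(t)+x-\eta_\alpha+2\theta K')-No_\P(1)$. So, locally uniformly in $x$, it equals
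\begin{equation}\label{size}
N\Bigl(\frac{e^c}{2\log2}\,e^{\eta_\alpha-g(t)-x}\,\varphi\Bigl(\frac{t-m-s_\alpha}w\Bigr)+o_\P(1)\Bigr).
\end{equation}
By \eqref{rest} and \eqref{size}, the height of a uniformly chosen particle above $g(t)$ is, given the system, asymptotically exponential with mean $1$ and independent of its tribe. Since $\theta\sim(\log N)^{1-1/r}$, this proves the second assertion of the theorem.

There are $N$ particles in all. So summing \eqref{size} with $x=0$ gives, up to a small error,
\begin{equation}\label{front}
e^{g(t)-h_k}=\frac{e^c}{2\log2}\sum_{\alpha\ R\text{-leading}}e^{\eta_\alpha-h_k}\,\varphi\Bigl(\frac{t-m-s_\alpha}w\Bigr).
\end{equation}
Interpolate $g$ linearly and put $f_k^N(s)=g(t_k+sw)-g(t_k)$. By \eqref{front} and $g(t)-h_k=O_\P(1)$, the sequence $f_{k+1}^N$ is tight for locally uniform convergence. This holds for every $k$.

\medskip\noindent\textbf{Step 3: the founders form a Poisson process.}
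At each time, divide $[0,1]$ into intervals, one for each tribe or initial tree, ordered by date and with lengths equal to their shares of the population. Give each new tribe a \emph{label}, chosen uniformly from the interval to which its founder's parent belongs. Let $\Pi_k^N$ be the point process of the triples
\[
\Bigl(\frac{s_\alpha-t_k}w,\ \eta_\alpha-g(s_\alpha),\ \text{label of }\alpha\Bigr).
\]
Consider a date $s$ with $|s-t_k|\le Sw$. Given the past, $w$ times the expected number of tribes of date $s$ with $\eta-g(s)>y$ and label at most $q$ is
\begin{equation}\label{intensity}
\frac2N\sum_{i=1}^NNw\,p\bigl(y-\theta(x_s(i)-Y_s)\bigr)\,q_i,
\end{equation}
where $q_i$ is the fraction of the interval of particle $i$ that lies below $q$.

By Lemma~\ref{lem:tail}, $Nw\,p(y-x)$ converges to $e^{r(x-y)}$ and is at most $C_ye^{\gamma x}$ for $x\ge0$. The young tribes contribute at most $wN^{3/4-0.9}$ to \eqref{intensity}. For the other particles, \eqref{all} on level $k-1$ and $\gamma<1-\eps$ give uniform integrability. So by Step~2, \eqref{intensity} converges in probability, uniformly in $s$, to
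\[
2q\int_0^\infty e^{r(x-y)}e^{-x}\,dx=\frac{2q}{1-r}\,e^{-ry}.
\]

Thus the compensator of $\Pi_k^N$ has a deterministic limit, and each slot contributes at most $N^{-0.9}$ to it. It follows that $\Pi_k^N$ converges to a Poisson process $\Pi_k$ with independent uniform labels, also conditionally on the past before the time window. (For a test function with value $\phi_j\ge0$ at the $j$th slot, consider the martingale $\prod_je^{-\phi_j}/\E[e^{-\phi_j}\mid\text{past}]$, stopped when the compensator exceeds a large constant. It shows that the conditional Laplace functional converges.) The intensity is a constant multiple of $e^{-ry}\,ds\,dy$. The constant amounts to a translation of $y$, which does not affect \eqref{polymer}, and we ignore it.

\medskip\noindent\textbf{Step 4: every limit is a stationary solution.}
Pass to a subsequence along which $c_N$ converges and $(f_k^N,\Pi_k^N,g(t_k)-h_k,h_{k+1}-h_k)_{k\in\Z}$ converges in law. Write $f_k$ for the limit of $f_k^N$. If $\alpha$ corresponds to the point $(s,y)$ of $\Pi_k^N$, then $\eta_\alpha=g(t_k)+f_k^N(s)+y$. Letting $N\to\infty$ and then $R\to\infty$ in \eqref{front} therefore gives (P1).

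By Step~3, the labelled process $\Pi_k$ is independent of $(f_j,\Pi_j)_{j<k}$, and the latter determines $f_k$ by (P1). This gives (P3). The invariance in (P2) is inherited from the stationarity of the particle system. By \eqref{regular} and Fatou's lemma, $\Delta=|\min_{[2,3]}f_0-\min_{[0,1]}f_0|$ is integrable. By (P1), the function $f_0(t)+t^2/2$ is smooth and convex, so $f_0'(0)\le\Delta+2$. A symmetric lower bound holds, and (P2) follows.

\medskip\noindent\textbf{Step 5: removing the slope.}
By the ergodic theorem, $f_k(t)/t$ has a limit $\rho_k$, the same for $t\to\infty$ and $t\to-\infty$. For $j\in\Z$ let $y_j$ be the largest $y$-coordinate of a point of $\Pi_k$ with $s\in[j,j+1]$. Then $y_j=o(|j|)$, and (P1) gives
\[
f_{k+1}(j)\ge\min_{[j,j+1]}f_k+y_j-\tfrac12-\log\mathcal Z_k.
\]
Letting $j\to\pm\infty$ shows that $\rho_{k+1}=\rho_k=:\rho$. By (P3), $\rho$ is independent of $\Pi$. Put
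\[
\tilde\Pi_k=\{(s+k\rho,y):(s,y)\in\Pi_k\},\qquad\tilde f_k(t)=f_k(t-k\rho)-f_k(-k\rho)-\rho t.
\]
The identity $\rho s-(t-s)^2/2=\rho t+\rho^2/2-(t+\rho-s)^2/2$ shows that $(\tilde f,\tilde\Pi)$ satisfies (P1), and that the shear $(k,s)\mapsto(k,s+k\rho)$ maps lineages to lineages. Properties (P2) and (P3) follow by conditioning on $\rho$. So $\tilde f$ is a flat stationary solution. By uniqueness, the merging levels for $(f,\Pi)$ have the law of $(\tau_{ij})$, whatever the subsequence.

\medskip\noindent\textbf{Step 6: the genealogy.}
By \eqref{rest} and \eqref{size}, the partition of $[0,1]$ at time $t_{k+1}+tw$ converges to the partition into intervals of lengths $\pi_k(t,s)$, ordered by $s$. The convergence is locally uniform in $t$. We can choose the tribes of the sampled particles by independent uniform points of $[0,1]$, and the label of a tribe determines the tribe of its founder's parent. In the limit, the labels are iid uniform and independent of the functions $f_k$ and the unlabelled points. In particular, they a.s.\ fall into the interiors of the intervals. Hence, for every $j$, the last $j$ tribes on the ancestral lines of the sample converge jointly to the first $j$ steps of $n$ merging lineages.

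It remains to locate the common ancestors within the tribes. Fix $\beta<1$. At a time $s$ with $|s-t_k|\le Sw$, at most $2^{\beta\ell+Sw}=o(N)$ particles descend from any one particle at time $t_k-\lfloor\beta\ell\rfloor$. By the uniform integrability in Step~3, a set of $o(N)$ particles contributes $o_\P(1)$ to \eqref{intensity}. Revealing the slots in order, we conclude that with high probability the points of $\Pi_k^N$ in a given compact set have founders with distinct ancestors at time $t_k-\lfloor\beta\ell\rfloor$. The same holds for the sampled particles, with $k=0$.

So if two ancestral lines first share a tribe on level $-j$, then with high probability their coalescence time lies between $(j-1)m+\lfloor\beta\ell\rfloor$ and $jm+wO_\P(1)$. Since $\beta<1$ is arbitrary and all $\tau_{ij}$ are finite, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
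Here $w$ is bounded, and $t=Bw$ is at most $\log_2N+C$. We sample at time $t$. As $Y$ is non-decreasing, $\E|g(s+1)-g(s)|\le2\theta v\le2$. So by \eqref{regular} there is an $M$ with $\P(g(t+1)\ge g(0)+M-1)\le1/4$. By doubling, the probability that at least $N/2$ particles have height at least $g(0)+M$ at time $t$ is then at most $1/4$.

Let $\mathcal J$ be the event that exactly one slot of date $0$ has $\theta(X-L)>M+A+C_0+1$. Its probability is bounded below by Lemma~\ref{lem:tail}(a). Condition on $\mathcal J$. Colour this child and its descendants red, and all other particles blue. By monotonicity, the blue particles are stochastically dominated by the unconditioned system. So with probability at least $3/4$, fewer than $N/2$ blue particles have height at least $g(0)+M$ at time $t$.

With probability at least $3/4-o(1)$, the event $\cE$ holds and the tribe founded by the red child is good. Then $g(t)\ge g(0)+M$ by \eqref{lower}. Hence, with conditional probability at least $1/2-o(1)$, at least half of the population at time $t$ is red. In that case the whole sample is red with probability at least $2^{-n}$.
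\end{proof}

\subsection*{Directed polymer}

For smooth potentials with exponential moments, Bakhtin and Li \cite{BL19} used the shear invariance from Step~5 to prove that the stationary solution of a given slope is unique and that polymers forget their starting points. Their assumptions exclude our environment. We prove both facts by an $L^1$ contraction argument of the kind familiar from conservation laws.

Let $\nu$ be a measure on $\R$ which has all exponential moments and whose support is unbounded in both directions. Let $\nu_t$ be the probability measure proportional to $e^{ts}\nu(ds)$, and put
\[
J(t,z)=\partial_t\,\nu_t((z,\infty))=\Cov_{\nu_t}(s,\1_{s>z}).
\]
The function $J(t,\cdot)$ is strictly positive and unimodal. By Fubini's theorem,
\begin{equation}\label{transport}
\int J(t,z)\,dt=1,\qquad\partial_t\int\phi\,d\nu_t=\Cov_{\nu_t}(s,\phi(s))=\int J(t,z)\phi'(z)\,dz
\end{equation}
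for every $C^1$ function $\phi$, possibly vector-valued, with $\int_0^z\|\phi'\|=O(|z|)$. Each family $\pi_k(t,\cdot)$ is of the form $\nu_t$. Below, the growth condition always holds by the ergodic theorem. If $J$ and a random function $\Phi\ge0$ are jointly invariant in law under translations, then
\begin{equation}\label{mass}
\E\int J(0,z)\Phi(z)\,dz=\E\Bigl[\Phi(0)\int J(-z,0)\,dz\Bigr]=\E[\Phi(0)].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:pol}]
\textbf{Part (a).} Steps 1--5 above construct a flat stationary solution. Let $f$ and $\hat f$ be two such solutions, realised as conditionally independent given $\Pi$. Their joint law has the invariance in (P2). Put $d_k=f_k-\hat f_k$.

For $q\in[0,1]$ define $\pi^q(t,\cdot)$ like $\pi_0(t,\cdot)$, using $\hat f_0+qd_0$ in place of $f_0$. It is well defined by H\"older's inequality. Let $J^q$ be the associated kernel and $\bar J=\int_0^1J^q\,dq$. By (P1), the mean of $\pi_0(t,\cdot)$ is $t+f_1'(t)$, and likewise for $\hat f$. Differentiating the mean of $\pi^q(t,\cdot)$ in $q$ gives
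\[
d_1'(t)=\int_0^1\Cov_{\pi^q(t,\cdot)}(s,d_0(s))\,dq=\int\bar J(t,z)\,d_0'(z)\,dz.
\]
By \eqref{mass},
\[
\E|d_1'(0)|\le\E\int\bar J(0,z)|d_0'(z)|\,dz=\E|d_0'(0)|.
\]
The two ends are equal and finite. As $\bar J>0$, the function $d_0'$ a.s.\ does not change sign. Therefore $t^{-1}\int_0^t|d_0'|=|d_0(t)|/t\to0$, and the ergodic theorem gives $\E|d_0'(0)|=0$. So $f=\hat f$. Applied to two copies of one solution, this shows that the solution is a function of $\Pi$.

\medskip\noindent\textbf{Part (b).} We first show that a lineage forgets its starting point. Given $\Pi$, let $Q_j(t)$ be the law after $j\ge1$ steps of the lineage started at $t$ on level $0$. Let $\hat Q_j(t)$ be the same for level $-1$. We view these laws as vectors with the $l^1$ norm. The quantity $\|Q_j'(t)\|$ is non-increasing in $j$, and $\|Q_1'(t)\|^2$ is at most the variance of $\pi_{-1}(t,\cdot)$. This variance equals $1+f_0''(t)$, which has mean $1$ by (P2). So the numbers $e_j=\E\|Q_j'(0)\|$ are non-increasing and at most $1$.

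Let $J$ be the kernel of $\pi_{-1}$. By \eqref{transport}, $Q_{j+1}'(0)=\int J(0,z)\hat Q_j'(z)\,dz$. Let $u$ be the vector of signs of $Q_{j+1}'(0)$. Then $\int_{-R}^R\langle u,\hat Q_j'(z)\rangle\,dz\le2$ for every $R$. Using \eqref{mass}, we get
\begin{align*}
e_j-e_{j+1}&=\E\int J(0,z)\bigl(\|\hat Q_j'(z)\|-\langle u,\hat Q_j'(z)\rangle\bigr)\,dz\\
&\ge\E\Bigl[\inf_{|z|\le R}J(0,z)\,\Bigl(\int_{-R}^R\|\hat Q_j'(z)\|\,dz-2\Bigr)_+\Bigr].
\end{align*}
The left side tends to $0$ as $j\to\infty$, and the infimum is positive. Hence $\lim_j\int_{-R}^R\|\hat Q_j'\|\le2$ a.s., and taking expectations gives $2R\lim_je_j\le2$. As $R$ is arbitrary, $e_j\to0$. Thus, almost surely,
\begin{equation}\label{forget}
\lim_{j\to\infty}\|Q_j(t)-Q_j(t')\|=0\qquad\text{for all }t,t',
\end{equation}
and the same holds on every level.

Now let two lineages move independently, without merging. Let $h$ be the probability, given $\Pi$, that they meet infinitely often. By \eqref{forget} and the Markov property, $h$ depends neither on the starting points nor on the common starting level. L\'evy's zero--one law gives $h\in\{0,1\}$. Since $h$ is a shift-invariant function of the iid sequence $\Pi$, it is deterministic.

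By (P1), the path $s_0=0,s_1,\dots,s_j$ through points $(s_i,y_i)\in\Pi_{-i}$ has probability proportional to
\begin{equation}\label{gibbs}
e^{f_{-j}(s_j)}\prod_{i=1}^je^{y_i-(s_i-s_{i-1})^2/2}.
\end{equation}
So $Q_j(0)$ gives the point $(s,y)\in\Pi_{-j}$ a mass proportional to $e^y\Psi(s)$, where the positive function $\Psi$ is independent of $\Pi_{-j}$ by (P3). Given $\Psi$, the numbers $e^y\Psi(s)$ form a Poisson process with intensity $(\int\Psi^r)\,x^{-1-r}dx$. Their sum is finite, so $\int\Psi^r<\infty$. Hence the ranked masses of $Q_j(0)$ have law $\mathrm{PD}(r,0)$ for every $j$, and the sum of their squares has mean $1-r$, see \cite{PY97}.

The two lineages therefore meet on each given level with probability $1-r$. Fatou's lemma gives $h\ge1-r$, so $h=1$. This proves (b).

\medskip\noindent\textbf{Part (c).} The first claim was just proved. For the second, let $s,s'$ be the first steps of two lineages. For $j\ge2$, \eqref{transport} gives
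\[
Q_j'(0)=\tfrac12\,\E\bigl[(s-s')(\hat Q_{j-1}(s)-\hat Q_{j-1}(s'))\bigm|\Pi\bigr].
\]
By the coupling inequality, $\|\hat Q_{j-1}(s)-\hat Q_{j-1}(s')\|\le2\P(\tau_{12}>j\mid\Pi,s,s')$. Since $\E[(s-s')^2]=2$, we get
\[
e_j\le\E\bigl[|s-s'|;\tau_{12}>j\bigr]\le\sqrt{2\P(\tau_{12}>j)}.
\]
It remains to show that $e_j\ge1/(Cj)$.

Choose $M$, independent of $j$, such that $|f_{-j}(s)|\le M(1+|s|)$ for all $s$ with probability at least $0.95$. Let $\Xi_{i,n}$ be the sum of $e^y$ over the points of $\Pi_{-i}$ with $s\in[n,n+1)$. These are iid positive $r$-stable variables, so $\E[\Xi^{r/2}]$ and $\E|\log\Xi|$ are finite. On the event just described, the sum of \eqref{gibbs} over all paths is at least $e^{-2M-j/2}\prod_i\Xi_{i,0}$. The same sum with an extra factor $e^{|s_j|}$ is at most
\[
\sum_{k_1,\dots,k_j\in\Z}e^{(M+1)(2+|k_j|)}\prod_{i=1}^j\Xi_{i,k_i}\,e^{-(|k_i-k_{i-1}|-1)_+^2/2},\qquad k_0=0.
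\]
By subadditivity of $x\mapsto x^{r/2}$, the moment of order $r/2$ of this expression is at most $e^{Cj}$. So $\E[e^{|s_j|}\mid\Pi]\le e^{Cj}$ with probability at least $0.9$, and $\P(|s_j|\ge C_1j)\le1/5$ for some constant $C_1$. By translation invariance,
\[
2C_1j\,e_j\ge\E\|Q_j(2C_1j)-Q_j(0)\|\ge2\Bigl(\frac45-\frac15\Bigr)>1.\qedhere
\]
\end{proof}

\end{document}
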